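\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\e}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Probabilistic commutator identities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a general commutator word is a probabilistic identity of a residually finite or compact group if and only if the group virtually satisfies it. Finite generation is not assumed.

We also show that a finite group in which $[x_1,\ldots,x_k]$ vanishes with probability at least $\e$ has a nilpotent subgroup of class at most $2k-2$ and of index bounded in terms of $k$ and $\e$ alone. The class $2k-2$ is optimal for every $k\ge 2$.
\end{abstract}

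\maketitle

\section{Introduction}

A theorem of Shalev \cite[Theorem 1.1]{S} states that if the commutator $w_k=[x_1,\ldots,x_k]$ vanishes with positive probability in the profinite completion of a finitely generated residually finite group, then this group is virtually nilpotent of class less than $k$. The proof bounds the index of the nilpotent subgroup in terms of $k$, the probability and the number of generators.

Martino, Tointon, Valiunas and Ventura \cite{MTVV} removed finite generation from the qualitative statement, extending the case $k=2$ of L\'evai and Pyber \cite{LP}. They asked whether the result holds for all compact groups, and what can be said with bounds that do not involve the number of generators. The first question was settled for $k=2$ in \cite{HR} and for $k=3$ in \cite{AS1}; see \cite{AS2} for a partial result for all $k$. The second was settled for $k=2$ by Peter Neumann \cite{N} and for $k=3$ by Eberhard and Shumyatsky \cite{ES}. Shalev also asked for an analogue of his theorem for solvability. Here we address these three problems.

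Given a word $w$ in $k$ variables and a compact Hausdorff group $G$, let $P_{G,w}(g)$ denote the Haar measure of the set of $x\in G^k$ with $w(x)=g$. We call $w$ a \emph{probabilistic identity} of a residually finite group $\Gamma$ if $P_{\widehat\Gamma,w}(1)>0$.

The \emph{general commutator words}, also known as outer or multilinear commutators, are defined recursively. A variable is such a word, of height $0$. If $u,v$ are such words in disjoint sets of variables, then so is $[u,v]=u^{-1}v^{-1}uv$, and its height is one more than the larger of their heights. The \emph{weight} is the number of variables. Besides $w_k$, the basic examples are the derived words $\delta_k$. As in \cite{S}, $\delta_1=x_1$, and $\delta_{k+1}$ is the commutator of two disjoint copies of $\delta_k$.

Our first result covers all of these words.

\begin{thm}\label{main}
Let $G$ be a compact group and let $w$ be a general commutator word. Then $P_{G,w}(g)>0$ for some $g\in G$ if and only if $w$ is an identity of an open normal subgroup of $G$.
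\end{thm}

For $w=w_k$ this answers the question of \cite{MTVV} on compact groups. Passing to profinite completions gives the following.

\begin{cor}\label{rf}
A general commutator word is a probabilistic identity of a residually finite group $\Gamma$ if and only if it is an identity of a finite index normal subgroup of $\Gamma$. In particular, $\delta_k$ is a probabilistic identity of $\Gamma$ if and only if $\Gamma$ is virtually solvable of derived length less than $k$.
\end{cor}

Thus both parts of \cite[Problem 3.7]{S} have a positive answer, even without finite generation. Theorem \ref{main} rests on a gap theorem for cosets.

\begin{thm}\label{gap}
Let $w$ be a general commutator word of weight $k$, and let $N$ be a closed normal subgroup of a compact group $G$. Suppose $w$ is not an identity of $N$. Choose $x_1,\ldots,x_k$ independently and uniformly from any given cosets $g_1N,\ldots,g_kN$. Then, for every $g\in G$,
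\[
Prob(w(x_1,\ldots,x_k)=g)\le 1-4^{-k}.
\]
\end{thm}

A gap on cosets for the words $w_k$ appears in \cite{AS2}, and a gap for the metabelian word in finite groups is proved in \cite{DJMN}. See \cite{ABGK} for related results on random walks.

We turn to bounds for finite groups with no restriction on the number of generators. We write $\gamma_i$ for the terms of the lower central series.

\begin{thm}\label{finite}
Let $k\ge2$ and $\e>0$. Let $G$ be a finite group with $P_{G,w_k}(g)\ge\e$ for some $g\in G$. Then $G$ has a normal subgroup $N$, nilpotent of class at most $2k-2$, such that $|G:N|$ and $|\gamma_{2k-2}(N)|$ are bounded in terms of $k$ and $\e$ only.
\end{thm}

The cases $k=2,3$ are the theorems of \cite{N} and \cite{ES} mentioned above. The case $k\ge4$ is left open in \cite{ES}, and to our knowledge no bound on the class was known there. Our proof differs from that of \cite{ES} and is elementary. A similar doubling of the class occurs in the work of Hempel and Palac\'in \cite{HP} on bounded FC-nilpotent groups; see also \cite{P}.

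The next result shows that $2k-2$ cannot be lowered in Theorem \ref{finite}, in either of its occurrences. For $k=3$ the first such examples were given in \cite{ES}.

\begin{prop}\label{sharp}
For each $k\ge2$ there are $\e_k>0$ and finite $2$-groups $G_d$ $(d\ge1)$ with the following properties.

(i) $P_{G_d,w}(1)\ge\e_k$ for every general commutator word $w$ of weight $k$.

(ii) No subgroup of $G_d$ of index less than $2^{d/2}$ satisfies a general commutator identity of weight at most $2k-2$. In particular, no such subgroup has class less than $2k-2$.
\end{prop}

There is also a uniform result for every general commutator word.

\begin{thm}\label{solvable}
Let $w$ be a general commutator word of height $h$, and let $G$ be a finite group with $P_{G,w}(g)\ge\e>0$ for some $g\in G$. Then $G$ has a solvable normal subgroup of derived length at most $(h+1)^2$ whose index is bounded in terms of $w$ and $\e$ only.
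\end{thm}

Bors and Shalev \cite{BS} obtained a solvable normal subgroup of bounded index for certain words. In Theorem \ref{solvable} the derived length is bounded as well, independently of $\e$. We do not claim that $(h+1)^2$ is optimal.

Shalev calls a word $w$ \emph{good} if, for each $\e>0$, the finite groups $G$ with $\max_g P_{G,w}(g)\ge\e$ share a non-trivial identity. By Theorem \ref{solvable}, such groups satisfy a derived word evaluated at $m$th powers, for a suitable $m=m(w,\e)$. This solves \cite[Problem 3.5]{S}.

\begin{cor}
All general commutator words are good.
\end{cor}

None of our proofs depends on the classification of finite simple groups.

\bigskip

\section{Proofs}

We first prove Theorems \ref{gap} and \ref{main}, then Theorem \ref{finite} and Proposition \ref{sharp}, and lastly Theorem \ref{solvable}. A quantity is called \emph{bounded} if it is bounded above in terms of the parameters of the statement being proved, independently of the groups.

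Representations are continuous, unitary and finite-dimensional. If $\pi$ has degree $d$, we give the $d\times d$ matrices the inner product $\langle S,T\rangle=\tr(ST^*)/d$, with norm $\|\cdot\|$. The operator norm is $\|\cdot\|_{op}$. The conjugation representation $\sigma_\pi(a)S=\pi(a)S\pi(a)^{-1}$ is unitary, and
\begin{equation}\label{trace}
\tr\pi([a,b])/d=\langle\sigma_\pi(a)\pi(b),\pi(b)\rangle.
\end{equation}

\begin{lem}\label{base}
Let $U,V$ be closed normal subgroups of a compact group $G$, and let $\pi$ be an irreducible representation of $G$ which is non-trivial on $[U,V]$. Then $\E_{a\in U,\,b\in V}\,\pi([a,b])$ is a scalar $\lambda$ with $0\le\lambda\le1/2$.
\end{lem}

\begin{proof}
The average is a scalar by Schur's lemma. Let $\mathcal A$ be the linear span of $\pi(V)$, and let $\mathcal B$ consist of the elements of $\mathcal A$ that commute with $\pi(U)$. These are unital $*$-algebras invariant under conjugation by $G$, and $\mathcal B\ne\mathcal A$. Since $\pi$ is irreducible, $G$ permutes the simple components of each of them transitively. Hence $\mathcal A\cong M_r(\mathbb C)^t$ and $\mathcal B\cong M_q(\mathbb C)^s$ for some $r,t,q,s$, and the $t$ distinct constituents of $\pi|_V$ have equal multiplicities.

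Schur orthogonality on $V$ now gives
\[
\E_{b\in V}|\langle\pi(b),S\rangle|^2=\|S\|^2/(tr^2)\qquad(S\in\mathcal A).
\]
Averaging $\sigma_\pi$ over $U$ gives the orthogonal projection $Q$ of $\mathcal A$ onto $\mathcal B$. Using (\ref{trace}) and summing over an orthonormal basis of $\mathcal B$, we obtain
\[
\lambda=\E_{b\in V}\|Q\pi(b)\|^2=\dim\mathcal B/\dim\mathcal A.
\]
Consider the $t\times s$ matrix recording the multiplicities of the simple $\mathcal B$-modules in the simple $\mathcal A$-modules. By transitivity, its rows have a common sum $\alpha$ and its columns have a common sum $\beta$. Then $r=\alpha q$ and $t\alpha=s\beta$, so $\dim\mathcal A/\dim\mathcal B=\alpha\beta$. This is an integer greater than $1$, and the lemma follows.
\end{proof}

For a closed normal subgroup $N$ of $G$, set $N_w=N$ if $w$ is a variable, and let $N_{[u,v]}$ be the closure of $[N_u,N_v]$. Then $N_w$ is normal in $G$, lies in $N$, and contains all the values of $w$ on $N$.

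\begin{prop}\label{spectral}
Let $w$ be a general commutator word of weight $k$, and let $N$ be a closed normal subgroup of a compact group $G$. Put $Z=w(x_1,\ldots,x_k)$, where the $x_i$ are independent and uniform in given cosets $g_iN$. If a representation $\pi$ of $G$ has no non-zero $N_w$-fixed vector, then
\[
\|\E\,\pi(Z)\|_{op}^2\le1-4^{1-k}.
\]
\end{prop}

\begin{proof}
We first note a consequence of the assertion for a given word $w$. For any representation $\sigma$ of $G$ and any vectors $\xi,\zeta$,
\begin{equation}\label{poincare}
\E\|\sigma(Z)^{-1}\xi-\zeta\|^2\ge\frac{4^{1-k}}{2}\,\E_{a\in N_w}\|\sigma(a)^{-1}\xi-\xi\|^2.
\end{equation}
Indeed, the orthogonal complement of the $N_w$-fixed vectors is $G$-invariant. Let $\xi'$ be the projection of $\xi$ to it. The left side of (\ref{poincare}) is at least
\[
\|\xi'\|^2-\|\E\,\sigma(Z)^{-1}\xi'\|^2\ge4^{1-k}\|\xi'\|^2,
\]
while the expectation on the right equals $2\|\xi'\|^2$.

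We now argue by induction on $k$. For $k=1$ we have $\E\,\pi(Z)=0$. Let $w=[u,v]$, where $u,v$ have weights $i,j$, and write $Z=[X,Y]$ accordingly. The random elements $X,Y$ are independent, and each takes values in a single coset of $N$. In the rest of the proof we write $g$ for $\pi(g)$.

Put $A=\E Z$. The distribution of $Z$ is invariant under conjugation by $N$, so $A$ commutes with $N$. Hence so does the orthogonal projection $P$ onto the top eigenspace of $A^*A$. We have
\begin{equation}\label{variance}
\E\|ZP-AP\|^2=(1-\|A\|_{op}^2)\|P\|^2.
\end{equation}
The projections $P_1=YPY^{-1}$ and $P_2=XP_1X^{-1}$ commute with $N$. They are constant, since they depend only on the cosets $XN$ and $YN$.

Multiplying on the left by $X$ gives
\[
\|ZP-AP\|=\|Y^{-1}(XP_1)Y-XAP\|.
\]
Fix $X$ and apply (\ref{poincare}) to $v$ and $\sigma_\pi$. It follows that
\[
\E\|ZP-AP\|^2\ge\frac{4^{1-j}}2\,\E_X\E_{b\in N_v}\|b^{-1}XP_1b-XP_1\|^2.
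\]
Multiplying on the left by $X^{-1}b$ gives
\[
\|b^{-1}XP_1b-XP_1\|=\|X^{-1}(bP_2)X-bP_1\|.
\]
Fix $b$ and apply (\ref{poincare}) to $u$. Since $\|a^{-1}bP_2a-bP_2\|=\|[b,a]P_2-P_2\|$ for $a\in N_u$, we get
\[
\E\|ZP-AP\|^2\ge4^{1-k}\,\E_{a\in N_u,\,b\in N_v}\|[b,a]P_2-P_2\|^2.
\]
Lemma \ref{base} applies to every irreducible constituent of $\pi$. So the last expectation, which equals $2\|P_2\|^2-2\langle\E[b,a]\,P_2,P_2\rangle$, is at least $\|P_2\|^2=\|P\|^2$. Comparison with (\ref{variance}) finishes the induction.
\end{proof}

Theorem \ref{gap} follows quickly.

\begin{proof}[Proof of Theorem \ref{gap}]
We have $N_w\ne1$. By the Peter--Weyl theorem, some irreducible representation $\pi$ of $G$ is non-trivial on $N_w$. As $N_w$ is normal, it fixes no non-zero vector. If $p=Prob(Z=g)$, then $\|\E\,\pi(Z)\|_{op}\ge p-(1-p)$. Therefore
\[
2p-1\le(1-4^{1-k})^{1/2}\le1-2\cdot4^{-k}.\qedhere
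\]
\end{proof}

For profinite groups and the words $w_k$, the passage from a gap on cosets to an open subgroup appears in \cite{AS2}. We combine this idea with approximation by Lie groups.

\begin{proof}[Proof of Theorem \ref{main}]
If $w$ has weight $k$ and is an identity of an open subgroup $N$, then $P_{G,w}(1)\ge|G:N|^{-k}$.

Conversely, suppose $F=w^{-1}(g)\subseteq G^k$ has Haar measure $\mu(F)>0$. Let $K$ range over the kernels of representations of $G$. The closed sets $F_K=w^{-1}(gK)$ form a downward directed family with intersection $F$. By compactness, every open set containing $F$ contains some $F_K$. By outer regularity we can therefore choose $K$ with
\[
\mu(F)>(1-4^{-k})\mu(F_K).
\]
Let $N/K$ be the identity component of the compact Lie group $G/K$. Then $N$ is open and normal in $G$. The word map on $(G/K)^k$ is real analytic, so on each connected component it is either constant or has null fibers. Thus $F_K$ is the union of a null set and some cosets of $N^k$. In one of these cosets $F$ has relative measure greater than $1-4^{-k}$. By Theorem \ref{gap}, $w$ is an identity of $N$.
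\end{proof}

\medskip

From here on all groups are finite. Our next goal is Theorem \ref{finite}. The first step replaces elements by their normal closures, using the centralizer argument of \cite{N} and \cite[Lemma 2.1]{S}. We write $X_i$ for the normal closure in $G$ of an element $x_i$.

\begin{lem}\label{closures}
For all $k\ge1$ and $\e>0$ there is $f_k(\e)>0$ such that $P_{G,w_k}(g)\ge\e$ implies
\[
Prob([X_1,\ldots,X_k]=1)\ge f_k(\e),
\]
where $x_1,\ldots,x_k\in G$ are independent and uniform.
\end{lem}

\begin{proof}
If $k=1$ then $|G|\le1/\e$, and we take $f_1(\e)=\e$. Let $k\ge2$ and $y=w_{k-1}(x_1,\ldots,x_{k-1})$. The solutions $x$ of $[y,x]=g$, if any, form a coset of $C_G(y)$. Hence $\E|G:C_G(y)|^{-1}\ge\e$. So with probability at least $\e/2$, the index of $C_G(y)$ is at most $n=\lfloor2/\e\rfloor$, and that of its normal core is at most $n!$. If $x_k$ lies in this core, then $y\in C_G(X_k)$. Thus
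\[
Prob(y\in C_G(X_k))\ge2\eta,\qquad\text{where }\eta=\e/(4\,n!).
\]
For a proportion at least $\eta$ of the elements $x_k$, the normal subgroup $C=C_G(X_k)$ therefore satisfies $P_{G/C,w_{k-1}}(1)\ge\eta$. For these $x_k$, induction gives $[X_1,\ldots,X_{k-1}]\le C$ with probability at least $f_{k-1}(\eta)$. We take $f_k(\e)=\eta f_{k-1}(\eta)$.
\end{proof}

The advantage of normal closures is that $[AB,C]=[A,C][B,C]$ for normal subgroups $A,B,C$. So the condition $[X_1,\ldots,X_k]=1$ defines a subgroup in each variable $x_i$ separately.

Borrowing a term from additive combinatorics \cite{BGM}, we call a set $R\subseteq G_1\times\cdots\times G_s$ \emph{transverse} if fixing all the coordinates but the $i$th always cuts out a subgroup of $G_i$. Fibers and intersections of transverse sets are transverse.

We also define \emph{$m$-large} subsets, by induction on $s$. For $s=0$ the product is a point, and only the whole product is $m$-large. For $s\ge1$, a set $F$ is $m$-large if there is a subgroup $B\le G_1$ of index at most $m$ such that the fiber $F_x\subseteq G_2\times\cdots\times G_s$ is $m$-large for every $x\in B$. The following facts are immediate by induction.
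\begin{itemize}
\item An $m$-large set has density at least $m^{-s}$.
\item The intersection of an $m$-large set and an $m'$-large set is $mm'$-large.
\item If $F$ is $m$-large and $H_i\le G_i$, then $F\cap\prod H_i$ is $m$-large in $\prod H_i$.
\item If $F$ is $m$-large, then so is the set of $(x_1,\ldots,x_{s-1})$ whose fiber contains a subgroup of $G_s$ of index at most $m$.
\end{itemize}

\begin{lem}\label{large}
A transverse set $R\subseteq G_1\times\cdots\times G_s$ of density at least $\e$ is $m$-large for some $m=m(s,\e)$.
\end{lem}

\begin{proof}
For $s=1$ the set $R$ is a subgroup. For $s\ge2$, let $\Omega$ consist of the $x\in G_1$ for which $R_x$ has density at least $\e/2$. Then $\Omega$ is symmetric, contains $1$, and has density at least $\e/2$. So $B=\langle\Omega\rangle$ has index at most $2/\e$.

Every $x\in B$ is a product of at most $6/\e$ elements of $\Omega$ (see \cite[Lemma 2.1]{E}). Indeed, in a shortest expression for $x$, the prefixes of lengths $0,3,6,\ldots$ give disjoint translates of $\Omega$. Since $R_{yz}\supseteq R_y\cap R_z$, the fiber $R_x$ contains an intersection of at most $6/\e$ sets, each of which is $m(s-1,\e/2)$-large by induction. The result follows.
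\end{proof}

The key step is the next lemma. It replaces subgroups that depend on a variable $x$ by subgroups that do not.

\begin{lem}\label{key}
Let $R\subseteq G_0\times G_1\times\cdots\times G_t$ be transverse, and let $0\le r<t$. Suppose that for each $x\in G_0$ there are subgroups $B_j(x)\le G_j$ $(1\le j\le t)$ of index at most $m$ such that $(x,y_1,\ldots,y_t)\in R$ whenever $y_j\in B_j(x)$ for at least $r$ values of $j$. Then $R\supseteq G_0\times H_1\times\cdots\times H_t$ for some subgroups $H_j\le G_j$ of index bounded in terms of $t$ and $m$.
\end{lem}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Let $r\ge1$ and $\eta=2^{-m}/(2t)$. Call a subgroup $K\le G_j$ \emph{popular} if $B_j(z)\le K$ for a proportion at least $\eta$ of the elements $z\in G_0$. Each $B_j(z)$ lies in at most $2^m$ subgroups. So $G_j$ has at most $2^m/\eta$ popular subgroups, all of index at most $m$. Their intersection $L_j$ has bounded index.

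Fix $x\in G_0$ and choose $z\in G_0$ uniformly. The subgroup $\langle B_j(x),B_j(z)\rangle$ is one of the at most $2^m$ subgroups containing $B_j(x)$, and it contains $B_j(z)$. Hence it is unpopular with probability less than $2^m\eta=1/(2t)$. The same holds with $xz$ in place of $z$. We can therefore fix $z$ such that, for all $j$,
\begin{equation}\label{join}
L_j\le\langle B_j(x),B_j(z)\rangle\quad\text{and}\quad L_j\le\langle B_j(x),B_j(xz)\rangle.
\end{equation}
Set $B_j'(x)=L_j\cap B_j(x)\cap B_j(z)\cap B_j(xz)$. Its index in $L_j$ is at most $m^3$.

We claim that $(x,y)\in R$ whenever $y\in\prod L_j$ and $y_j\in B'_j(x)$ for all $j$ in some set $J$ of size $r-1$. As $r-1\le t-2$, there are distinct indices $a,b\notin J$. Fix all the $y_j$ with $j\ne a,b$, and let $T\subseteq G_0\times G_a\times G_b$ be the resulting fiber of $R$. By hypothesis, $T$ contains
\[
\{z\}\times B_a(z)\times G_b\quad\text{and}\quad\{xz\}\times G_a\times B_b(xz).
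\]
Being transverse, it contains $\{x\}\times B_a(z)\times B_b(xz)$. It also contains $\{x\}\times B_a(x)\times G_b$, so by (\ref{join}) it contains $\{x\}\times L_a\times B_b(xz)$. Finally it contains $\{x\}\times G_a\times B_b(x)$, so by (\ref{join}) again it contains $\{x\}\times L_a\times L_b$. This proves the claim.

Now apply the induction hypothesis to $R\cap(G_0\times\prod L_j)$, with $r-1$, $m^3$ and the subgroups $B'_j(x)$.
\end{proof}

For $R\subseteq\prod G_j$ and a set $S$ of indices, let $R^S$ be the set of tuples $(x_j)_{j\in S}$ all of whose extensions lie in $R$. If $R$ is transverse, so is $R^S$. The next result is close in spirit to the comparison of tensor ranks in \cite{K} and \cite{ES}, but it needs no linear structure.

\begin{prop}\label{box}
Let $R\subseteq G_1\times\cdots\times G_{2k-1}$ be transverse. Suppose $R^S$ has density at least $\e$ for every set $S$ of $k$ indices. Then $R\supseteq H_1\times\cdots\times H_{2k-1}$ for some subgroups $H_j\le G_j$ of index bounded in terms of $k$ and $\e$.
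\end{prop}

\begin{proof}
Let $I$ be a sequence of $s$ distinct indices, where $0\le s\le k-1$, and let $J$ be a set of $2(k-s)-1$ further indices. Define $F(I,J,m)$ to be the set of tuples $x_I$ for which there are subgroups $B_j\le G_j$ $(j\in J)$ of index at most $m$ with
\[
\{x_I\}\times\prod_{j\in J}B_j\subseteq R^{I\cup J}.
\]
We show, by downward induction on $s$, that there is a bounded $m_s$ such that all the sets $F(I,J,m_s)$ are $m_s$-large. The case $s=0$ is the proposition.

If $s=k-1$ then $|I\cup J|=k$. In this case the assertion follows from Lemma \ref{large}, applied to $R^{I\cup J}$ with the index in $J$ placed last.

Let $s<k-1$. Choose $i\in J$, and put $J'=J\setminus\{i\}$ and $t=|J'|=2(k-s-1)$. With $m=m_{s+1}^t$, the set
\[
F=\bigcap_{l\in J'}F\big((I,i),\,J'\setminus\{l\},\,m_{s+1}\big)
\]
is $m$-large by induction. So for each $x_I$ in some $m$-large set there is a subgroup $B\le G_i$ of index at most $m$ with $\{x_I\}\times B\subseteq F$. Fix such $x_I$ and $B$, and consider the transverse set
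\[
\Big\{(x,y)\in B\times\prod_{j\in J'}G_j:\ (x_I,x,y)\in R^{I\cup J}\Big\}.
\]
For $x\in B$ and $j\in J'$, let $B_j(x)$ be the intersection, over $l\ne j$, of the subgroups of $G_j$ witnessing that $(x_I,x)\in F$. Then the hypothesis of Lemma \ref{key} holds with $r=t-1$. Its conclusion gives $x_I\in F(I,J,m_s)$ for a bounded $m_s\ge m$, as required.
\end{proof}

We deduce Theorem \ref{finite} by applying Proposition \ref{box} twice.

\begin{proof}[Proof of Theorem \ref{finite}]
By Lemma \ref{closures}, the transverse set
\[
D=\{x\in G^k:[X_1,\ldots,X_k]=1\}
\]
has density at least $f_k(\e)$. Let $R=\{x\in G^{2k-1}:[X_1,\ldots,X_{2k-1}]=1\}$. Since $[A,B]\le A\cap B$ for normal subgroups $A,B$, we have
\begin{equation}\label{delete}
[X_1,\ldots,X_n]\le[X_{i_1},\ldots,X_{i_k}]\qquad(1\le i_1<\cdots<i_k\le n).
\end{equation}
Thus $R^S\supseteq D$ whenever $|S|=k$. Proposition \ref{box} gives subgroups $H_j$ of bounded index with $\prod H_j\subseteq R$. The normal core $H$ of $\bigcap H_j$ has bounded index and satisfies $\gamma_{2k-1}(H)=1$.

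Put $c=2k-2$ and $Z=\gamma_c(H)$. Then $Z$ is central in $H$, and $w_c:H^c\to Z$ is a homomorphism in each variable. Let $\widehat Z$ be the dual group, and consider the transverse set
\[
T=\{(y,\lambda)\in H^c\times\widehat Z:\lambda(w_c(y))=1\},
\]
which has $2k-1$ coordinates. We check that it satisfies the hypothesis of Proposition \ref{box}.

Let $D^*$ be the set of tuples in $H^k$ all of whose permutations lie in $D$. Applying Lemma \ref{large} to each permuted copy of $D$ shows that $D^*$ is $m$-large in $H^k$ for a bounded $m$. If $S$ is a set of $k$ coordinates not including the last one, then $T^S\supseteq D^*$ by (\ref{delete}).

Now let $S$ consist of the last coordinate and a set $S_0$ of $k-1$ others. For each $x$ in an $m$-large subset of $H^{k-1}$ there is a subgroup $B\le H$ of index at most $m$ with $\{x\}\times B\subseteq D^*$. Substitute such an $x$ in the positions $S_0$ of $w_c$. We obtain a map $H^{k-1}\to Z$ which is a homomorphism in each variable. By (\ref{delete}), it is trivial as soon as one of its arguments lies in $B$. So it takes at most $m^{k-1}$ values, each of order at most $m$. These values generate a subgroup of $Z$ of bounded order, whose annihilator has bounded index in $\widehat Z$. Hence the density of $T^S$ is bounded below in terms of $k$ and $\e$.

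Proposition \ref{box} now gives $T\supseteq N_1\times\cdots\times N_c\times\Lambda$, where $N_j\le H$ and $\Lambda\le\widehat Z$ have bounded index. Let $N$ be the normal core in $G$ of $\bigcap N_j$. Then $N$ has bounded index and class at most $c$. Moreover $\Lambda$ annihilates $\gamma_c(N)$, so $|\gamma_c(N)|\le|\widehat Z:\Lambda|$.
\end{proof}

As in \cite{ES}, our examples are groups of units of graded algebras built from a bilinear form.

\begin{proof}[Proof of Proposition \ref{sharp}]
Let $c=2k-2$ and $V=V_1\oplus\cdots\oplus V_c$, where each $V_i$ is a copy of $\mathbb F_2^d$ with the standard dot product. Let $p_i:V\to\mathbb F_2^d$ be the projections. Let $A$ be the tensor algebra of $V$ modulo the terms of degree greater than $c$, and let $A^+$ be its part of positive degree. Define a linear functional $\phi$ on $A$ which vanishes in degrees less than $c$ and satisfies
\[
\phi(v_1\cdots v_c)=\prod_{i=1}^{k-1}(p_{2i-1}v_{2i-1})\cdot(p_{2i}v_{2i})\qquad(v_j\in V).
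\]
Let $I\subseteq A^+$ be the largest two-sided ideal contained in $\ker\phi$, and set $G_d=(1+A^+)/(1+I)$. We use the identity
\begin{equation}\label{units}
[1+a,1+b]-1=(1+a)^{-1}(1+b)^{-1}(ab-ba).
\end{equation}

To prove (i), let $a_1,\ldots,a_k\in A^+$. By (\ref{units}), $w(1+a_1,\ldots,1+a_k)-1$ lies in the ideal spanned by the products
\[
b_0a_{\tau(1)}b_1\cdots a_{\tau(k)}b_k,
\]
where $\tau$ is a permutation and the $b_j$ are homogeneous. So the value of $w$ is trivial in $G_d$ provided $\phi$ vanishes on all these products.

Expand each $a_i$ into homogeneous components, and consider a resulting term of degree $c$. Label each of its $c$ tensor positions by $i$ if it comes from $a_i$, and by $0$ if it comes from some $b_j$. Form a graph on $\{0,1,\ldots,k\}$ by joining the labels of positions $2i-1$ and $2i$, for $1\le i\le k-1$. This graph has $k+1$ vertices and $k-1$ edges, so it has a component $S$ not containing $0$. The value of $\phi$ on our term then has a factor which is a multilinear form in $(a_i)_{i\in S}$, and this form depends only on the labeling.

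The zero set of such a form is $2$-large in the additive group $(A^+)^k$. There are at most $(k+1)^c$ labelings. So all these forms vanish simultaneously with probability at least $\e_k=2^{-k(k+1)^c}$. This proves (i).

For (ii) it suffices to treat a word $w$ of weight exactly $c$, since an identity $w$ implies the identity $[w,x]$. Number its variables from left to right. Let $H\le1+A^+$ be the preimage of a subgroup of index less than $2^{d/2}$. The degree one components of the elements of $H$ form a subspace of $V$ of codimension less than $d/2$. This subspace meets each $V_i$ in dimension greater than $d/2$. Hence we can choose $h_i\in H$ with degree one components $v_i\in V_i$ such that $v_{2i-1}\cdot v_{2i}=1$ for $1\le i\le k-1$.

By (\ref{units}), $w(h_1,\ldots,h_c)-1$ is the corresponding Lie bracket of $v_1,\ldots,v_c$. The monomial $v_1\cdots v_c$ occurs once in its expansion, and $\phi$ vanishes on all the other monomials. So $\phi(w(h_1,\ldots,h_c)-1)=1$, and this value of $w$ is non-trivial in $G_d$.
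\end{proof}

\medskip

It remains to prove Theorem \ref{solvable}. For an irreducible character $\chi$ of $G$, write $\tilde\chi=\chi/\chi(1)$. For $N\lhd G$ and a word $w$ of weight $k$, put
\[
c^N_w(\chi)=\E_{x\in N^k}\,\tilde\chi(w(x)),\qquad c_w=c_w^G.
\]
Fourier inversion gives
\begin{equation}\label{fourier}
P_{N,w}(g)=\frac1{|G|}\sum_\chi\chi(1)\,c^N_w(\chi)\,\overline{\chi(g)}.
\end{equation}

Given a positive integer $n$, let $K_0=G$, and let $K_{i+1}$ be the intersection of the kernels of the irreducible characters of $K_i$ of degree at most $n$. These subgroups are characteristic in $G$.

\begin{lem}\label{chars}
Let $w$ be a general commutator word of height at most $h$. Then:

(i) $P_{G,w}(g)\le P_{G,w}(1)\le P_{N,w}(1)$ for all $g\in G$ and $N\lhd G$;

(ii) $P_{G,w}(1)\le|K_h|^{-1}+2^h/n^2$.
\end{lem}

\begin{proof}
Let $\pi$ afford $\chi$. For $b\in G$, let $m_\psi(b)$ be the squared norm of the $\psi$-isotypic component of $\pi(b)$ in $\sigma_\pi$. These numbers are non-negative and sum to $1$. If $X$ is a random element whose distribution is invariant under conjugation, then (\ref{trace}) and Schur's lemma give
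\begin{equation}\label{mixture}
\E\,\tilde\chi([X,b])=\sum_\psi m_\psi(b)\,\E\,\tilde\psi(X).
\end{equation}
When this is real, it also equals $\E\,\tilde\chi([b,X])$.

We claim that $0\le c_w(\chi)\le c_w^N(\chi)$. For a variable, $c^N_w(\chi)$ is $1$ if $N\le\ker\chi$ and $0$ otherwise, so the claim holds. For $w=[u,v]$ it follows by induction, applying (\ref{mixture}) first to $u$ and then to $v$. Together with (\ref{fourier}), this proves (i).

Next we show by induction on $h$ that
\begin{equation}\label{small}
c_w(\chi)\le(2^h-1)/n^2\qquad\text{if }K_h\not\le\ker\chi.
\end{equation}
If $w$ is a variable, then $c_w(\chi)=0$. Let $w=[u,v]$, $K=K_{h-1}$ and $\eta=(2^{h-1}-1)/n^2$. By induction, $c_u(\psi)$ and $c_v(\psi)$ are at most $\eta+\E_{a\in K}\tilde\psi(a)$ for every irreducible $\psi$. Two applications of (\ref{mixture}) yield
\[
c_w(\chi)\le2\eta+\E_{a,b\in K}\,\tilde\chi([a,b]).
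\]
By Clifford's theorem, the irreducible constituents of $\chi|_K$ have a common degree $e$. By Frobenius' formula, the last expectation is $e^{-2}$. Since $K_h\not\le\ker\chi$, we have $e>n$, and (\ref{small}) follows.

Finally, take $N=G$ and $g=1$ in (\ref{fourier}). The characters trivial on $K_h$ contribute at most $|K_h|^{-1}$. By (\ref{small}), the others contribute at most $2^h/n^2$.
\end{proof}

We need two known theorems. By Jordan's theorem \cite[14.12]{I}, there is $J(n)$ such that every finite linear group over $\mathbb C$ of degree at most $n$ has an abelian normal subgroup of index at most $J(n)$. By a theorem of Khukhro and Makarenko \cite{KM}, a group with a subgroup of index $m$ satisfying a general commutator identity $w$ has a characteristic subgroup satisfying $w$ whose index is bounded in terms of $m$ and $w$.

\begin{proof}[Proof of Theorem \ref{solvable}]
Let $k$ be the weight of $w$, and take $n=\lceil(2^{h+1}/\e)^{1/2}\rceil$. By Lemma \ref{chars}, $|K_h|\le2/\e$, and $P_{K_i,w}(1)\ge\e$ for all $i$.

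Fix $i<h$ and put $K=K_i$. Let $L$ be the intersection of the normal subgroups of $K$ of index at most $J(n)$. By Jordan's theorem, $L'\le K_{i+1}$.

We construct a chain of normal subgroups of $K$ containing $L$, starting with $A_0=K$; a similar counting argument is used in \cite{MTVV} and \cite{AS2}. Suppose some value of $w$ on $A_j$ lies outside $L$. Then it lies outside a normal subgroup $B$ of $K$ of index at most $J(n)$, and we set $A_{j+1}=A_j\cap B$. The group $A_j/A_{j+1}$ does not satisfy $w$. Conditioning on the images of the variables in $K/A_j$ and applying Theorem \ref{gap} in $K/A_{j+1}$, we get
\[
\e\le P_{K/A_{j+1},w}(1)\le(1-4^{-k})P_{K/A_j,w}(1).
\]
So the construction stops after at most $4^k\log(1/\e)$ steps. Thus $K/L$ has a subgroup of bounded index satisfying $w$. By the Khukhro--Makarenko theorem it has a characteristic one, say $M_i/L$. Then $M_i\lhd G$. Every value of $\delta_{h+1}$ is a value of $w$, so $M_i/L$ has derived length at most $h$. Hence $M_i^{(h+1)}\le K_{i+1}$.

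Now let
\[
H=C_G(K_h)\cap\bigcap_{i<h}C_G(K_i/M_i).
\]
This is a normal subgroup of bounded index. For $i<h$ we have $(H\cap K_i)'\le M_i$, and so $(H\cap K_i)^{(h+2)}\le H\cap K_{i+1}$. Moreover $H\cap K_h$ is abelian. Therefore $H$ has derived length at most $h(h+2)+1=(h+1)^2$.
\end{proof}

\bigskip

\section{Related problems}

Theorem \ref{finite} and Proposition \ref{sharp} determine the best uniform nilpotency class. We have not determined its solvable counterpart.

\begin{prob}
Find the least $D(k)$ such that every finite group $G$ with $P_{G,\delta_k}(1)\ge\e$ has a subgroup of derived length at most $D(k)$ and of index bounded in terms of $k$ and $\e$. Is $D(k)$ bounded by a linear function of $k$?
\end{prob}

For $k\ge2$, Proposition \ref{sharp} and Theorem \ref{solvable} give $k\le D(k)\le k^2$.

The bounds on the index in Theorem \ref{finite} are effective, but they grow very rapidly.

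\begin{prob}
For fixed $k$, can $|G:N|$ and $|\gamma_{2k-2}(N)|$ in Theorem \ref{finite} be bounded by a quasipolynomial function of $1/\e$?
\end{prob}

Larsen and Shalev \cite{LS} asked whether every finitely generated residually finite group with a probabilistic identity satisfies an identity. Corollary \ref{rf} confirms this for general commutator words. The proof of Theorem \ref{main} applies to any word with a gap on cosets, which suggests the following.

\begin{prob}
Which other words, for instance among the Engel words, satisfy Theorem \ref{gap} with some constant less than $1$?
\end{prob}

\bigskip

\end{document}
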